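\documentclass[final,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathcal{S}_p}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Sharp Schatten class Lipschitz estimates]{Sharp Schatten class Lipschitz estimates for the singular value functional calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1<p<\infty$ and $p^*=\max\{p,p/(p-1)\}$. We prove that applying a real $1$-Lipschitz function, vanishing at zero, to the singular values of an operator is $(p^*-1)$-Lipschitz in the Schatten $p$-norm, and that this constant is optimal. A sharp estimate for complex functions is also given. The proof identifies $p^*-1$ as the best constant in the Potapov--Sukochev inequality and as the UMD constant of the Schatten class.
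\end{abstract}

\maketitle

\section{Introduction}

Let $f:\R_+\to\C$ be a Lipschitz function with $f(0)=0$, where $\R_+=[0,\infty)$. If $A=U\Sigma V^*$ is a singular value decomposition of a matrix, put $f_s(A)=Uf(\Sigma)V^*$. Maps of this kind, such as singular value thresholding, are basic steps in algorithms for matrix optimization, and one wants to know by how much they can amplify an error in $A$. We measure errors in the norm $\|A\|_p=(\tr|A|^p)^{1/p}$ of the Schatten class $\Sp$, and write
\[
\|f_s\|_{\Lip,p}=\sup_{A\neq B}\frac{\|f_s(A)-f_s(B)\|_p}{\|A-B\|_p},
\]
where $A$ and $B$ range over square matrices of all sizes. Throughout, $1<p<\infty$ and $p^*=\max\{p,p/(p-1)\}$.

The case $p=2$ was settled by Andersson, Carlsson and Perfekt \cite{ACP}. They proved that $\|f_s\|_{\Lip,2}\le\sqrt2\,\|f\|_{\Lip}$, with $\sqrt 2$ optimal, and that $\|f_s\|_{\Lip,2}=\|f\|_{\Lip}$ for real $f$.

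For other exponents, what is known comes from the classical functional calculus. Potapov and Sukochev \cite{PS} proved that
\begin{equation}\label{eq:PS}
\|g(A)-g(B)\|_p\le C_p\|g\|_{\Lip}\|A-B\|_p
\end{equation}
for self-adjoint $A,B$ and Lipschitz $g$ on $\R$. Caspers, Montgomery-Smith, Potapov and Sukochev \cite{CMPS} showed that the least such $C_p$ lies between two absolute multiples of $p^2/(p-1)$. Their proof bounds $C_p$ by a multiple of the UMD constant of $\Sp$, whose order of growth had been found by Randrianantoanina \cite{R}; see also \cite{PX}. A weak type endpoint was obtained in \cite{CPSZ}, and another approach to \eqref{eq:PS} in \cite{CGPT}. Recently Long \cite{Long} determined the exact norms of the Hilbert transform on $L^p(\R;\Sp)$ and of triangular truncation on $\Sp$, by methods different from ours. To our knowledge, neither the best $C_p$ nor the UMD constant of $\Sp$ has previously been determined for any $p\ne2$.

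Our main result is as follows. Here $\bar f$ is the complex conjugate of $f$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, and let $f:\R_+\to\C$ be Lipschitz with $f(0)=0$. If $A,B$ are bounded operators on a separable Hilbert space and $A-B\in\Sp$, then
\begin{equation}\label{eq:main}
\|f_s(A)-f_s(B)\|_p^p+\|\bar f_s(A)-\bar f_s(B)\|_p^p\le 2(p^*-1)^p\|f\|_{\Lip}^p\|A-B\|_p^p.
\end{equation}
In particular $\|f_s\|_{\Lip,p}\le 2^{1/p}(p^*-1)\|f\|_{\Lip}$, and if $f$ is real-valued, then
\begin{equation}\label{eq:mainreal}
\|f_s\|_{\Lip,p}\le (p^*-1)\|f\|_{\Lip}.
\end{equation}
The constants in \eqref{eq:main} and \eqref{eq:mainreal} are the best possible. In fact, there is a single non-zero real $f$ for which \eqref{eq:mainreal} is an equality for every $p$.
\end{theorem}

At $p=2$ we recover both constants of \cite{ACP}. For complex $f$ and $p\neq2$, the best constant for the first term of \eqref{eq:main} on its own lies between $p^*-1$ and $2^{1/p}(p^*-1)$; we do not determine it.

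Along the way we show that the best constant in \eqref{eq:PS} is $p^*-1$ (Theorem \ref{thm:sa}), and that Burkholder's inequality for martingale transforms \cite{Bu} holds in $\Sp$ with its scalar constant $p^*-1$ (Theorem \ref{thm:mart}). Both results rest on one function of two Hermitian matrices, constructed in Section \ref{s3}.

\section{The singular value functional calculus}\label{s2}

Let $A$ be a bounded operator on a separable Hilbert space $\mathcal H$, with polar decomposition $A=U|A|$. For a continuous $f:\R_+\to\C$ with $f(0)=0$ we define
\[
f_s(A)=Uf(|A|).
\]
For matrices this agrees with the definition in the introduction, and for $A\geq0$ it gives $f_s(A)=f(A)$. The link with the classical calculus is the Hermitian dilation
\[
\widetilde A=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad\text{for which}\quad \widetilde A^{\,2}=\begin{pmatrix}AA^*&0\\0&A^*A\end{pmatrix}.
\]
The following fact is standard.

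\begin{lemma}\label{lem:dil}
Let $f:\R_+\to\C$ be Lipschitz with $f(0)=0$, and let $g$ be its odd extension to $\R$. Then $\|g\|_{\Lip}=\|f\|_{\Lip}$ and
\[
g(\widetilde A)=\begin{pmatrix}0&f_s(A)\\ \bar f_s(A)^*&0\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
For $s,t\ge0$ we have $|g(s)-g(-t)|\le|f(s)|+|f(t)|\le\|f\|_{\Lip}(s+t)$, which gives the first claim. The upper right corner of $\widetilde A^{\,2k+1}$ is $A(A^*A)^k=U|A|^{2k+1}$, so the formula holds for odd polynomials. It extends to $g$ by uniform approximation on $[-\|A\|,\|A\|]$.
\end{proof}

\section{A matrix Bellman function}\label{s3}

We follow Burkholder's method \cite{Bu}, which calls for a function that is concave in certain directions and has a suitable lower bound. For a Hermitian matrix $z$, let $z_\pm\ge0$ be its positive and negative parts. Scalars are identified with multiples of the identity matrix. For Hermitian $n\times n$ matrices $x,y$, define
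\[
\Gamma(m;x,y)=\tr\Big[\tfrac13(m-y)_+^3+\tfrac13y^3-mx^2\Big],\qquad G(x,y)=\min_{m\ge0}\Gamma(m;x,y).
\]
For $m\geq0$ we have $\|(m-y)_+\|\ge\|m\|-\|y\|$ in operator norm. Thus, when $(x,y)$ stays in a bounded set, $m$ may be restricted to a fixed compact set. Hence the minimum is attained and $G$ is continuous.

If $n=1$, then $G(x,y)=\frac13(y-2|x|)(y+|x|)_+^2$, a one-sided form of Burkholder's function for $p=3$. The exponent $3$ is special for matrices because of the identity
\begin{equation}\label{eq:cubic}
\Gamma(m;x,y)=\tr\Big[\tfrac13m^3-m^2y+m(y^2-x^2)\Big]+\tfrac13\tr(m-y)_-^3,
\end{equation}
which follows from $z_+^3=z^3+z_-^3$ and the cyclicity of the trace.

\begin{lemma}\label{lem:concave}
Let $x,y,h,k$ be Hermitian matrices with $k^2\le h^2$. Then the function $\varphi(t)=G(x+th,y+tk)$ is concave on $\R$.
\end{lemma}

\begin{proof}
Let $m$ be a minimizer for $(x,y)$. Replacing $m$ by $m+(m-y)_-$ preserves positivity, leaves $(m-y)_+$ unchanged, and does not decrease $\tr (mx^2)$. We may therefore assume that $m\ge y$. Then $\|(m-y-tk)_-\|\le|t|\|k\|$. Since $\varphi(t)\le\Gamma(m;x+th,y+tk)$, with equality at $t=0$, formula \eqref{eq:cubic} gives
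\[
\varphi(t)+\varphi(-t)-2\varphi(0)\le 2t^2\tr\big(m(k^2-h^2)\big)+O(|t|^3).
\]
The trace on the right is non-positive. The same argument applies at every point of the line, so
\begin{equation}\label{eq:schwarz}
\limsup_{t\to0}\frac{\varphi(s+t)+\varphi(s-t)-2\varphi(s)}{t^2}\le0,\qquad s\in\R.
\end{equation}
If $\varphi$ were not concave, then neither would $\varphi(t)-\delta t^2$ be for small $\delta>0$. After subtraction of a suitable affine function, the latter would have a local minimum at some $s$. There the quotient in \eqref{eq:schwarz} is at least $2\delta$ for small $t$, a contradiction.
\end{proof}

The lower bound needs a trace inequality. Its proof uses the argument by which Petz \cite{Petz} established the monotonicity of quasi-entropies.

\begin{lemma}\label{lem:trace}
Let $a,b\ge0$ have orthonormal eigenbases $(u_i)$, $(v_j)$, with eigenvalues $(a_i)$, $(b_j)$. Then
\[
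\tr(a+b)^{3/2}\le\sum_{i,j}|\langle u_i,v_j\rangle|^2(a_i+b_j)^{3/2}.
\]
\end{lemma}

\begin{proof}
Consider the operator $Kz=az+zb$ on the $n\times n$ matrices with the Hilbert--Schmidt inner product. It has the orthonormal eigenbasis $(u_iv_j^*)$, with eigenvalues $a_i+b_j$. Hence the right hand side equals $\langle K^{3/2}I,I\rangle$.

Let $(w_l)$ be an orthonormal eigenbasis of $a+b$. Define an isometry $V$ from $\C^n$ into the matrices by $Ve_l=w_lw_l^*$. Then $V^*KV$ is the diagonal matrix of the eigenvalues of $a+b$, and $Ve=I$ for $e=(1,\dots,1)$. Since $t^{3/2}$ is operator convex on $\R_+$, we have $(V^*KV)^{3/2}\le V^*K^{3/2}V$; see \cite[Chapter V]{Bhatia}. Evaluating the two quadratic forms at $e$ proves the lemma.
\end{proof}

Our Bellman function is
\[
\U(x,y)=G(x,y-1)+G(x,-y-1).
\]
It inherits the concavity in Lemma \ref{lem:concave}, and it satisfies
\begin{equation}\label{eq:origin}
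\U(-x,-y)=\U(x,y),\qquad \U(0,0)=\tfrac23\min_{m\geq 0}\tr\big[(m+1)^3-1\big]=0.
\end{equation}

We shall bound $\U$ from below by a function of $y$ minus a function of $x$, in such a way that equality holds along a prescribed curve in the scalar case. Call $(\xi,\eta)$ an \emph{admissible curve} if $\xi$ and $\eta$ are piecewise $C^1$ increasing homeomorphisms of $\R_+$ such that
\[
\xi(\mu)+\eta(\mu)=\mu,\qquad \eta-\xi\ \text{ is non-decreasing on }[1,\infty).
\]
To such a curve we associate $\chi,\psi\in C^1(\R_+)$, determined by $\chi(0)=\psi(0)=0$ and
\begin{equation}\label{eq:chipsi}
\chi'(\xi(\mu))=2\xi(\mu)(\mu-1)_+,\qquad \psi'(\eta(\mu))=(\eta(\mu)-\xi(\mu)-1)(\mu-1)_+.
\end{equation}
For $s=\xi(\mu)$ and $t=\eta(\mu)$ we then have
\begin{equation}\label{eq:oncurve}
\psi(t)-\chi(s)=\begin{cases}0,&\mu\le1,\\ \frac13(t-1)^3-(t-1)s^2-\frac23s^3,&\mu\ge1.\end{cases}
\end{equation}
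Indeed, the polynomial vanishes when $s+t=1$, and its partial derivatives in $s$ and $t$ are $-2s(s+t-1)$ and $(t-s-1)(s+t-1)$.

\begin{proposition}\label{prop:lower}
For every admissible curve and all Hermitian $x,y$,
\[
\U(x,y)\ge\tr\psi(|y|)-\tr\chi(|x|).
\]
\end{proposition}

\begin{proof}
We first reduce the claim to a scalar inequality. For $a\geq0$ and Hermitian $z$, the inequalities of H\"older and Young give $\tr(za)\le\frac13\tr z_+^3+\frac23\tr a^{3/2}$. Take $z=m-y$. If $a\ge x^2$, then $\tr(m(a-x^2))\ge0$ for all $m\geq0$, and we obtain
\begin{equation}\label{eq:dual}
G(x,y)\ge\tr\Big[\tfrac13y^3-ya-\tfrac23a^{3/2}\Big],\qquad a\ge x^2.
\end{equation}

Put $\theta=\xi\circ\eta^{-1}$, $s_1=\xi(1)$ and $t_1=\eta(1)=1-s_1$. Define continuous functions on $\R$ by
\[
\alpha(s)=(s^2-s_1^2)_+,\qquad
\beta(t)=\begin{cases}s_1^2,&t\ge t_1,\\ (1-t)^2,&|t|\le t_1,\\ (1-t)^2-\theta(-t)^2+s_1^2,&t\le-t_1.\end{cases}
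\]
For $\mu\ge1$ we have $\beta(-\eta(\mu))=(1+\mu)(1+\eta(\mu)-\xi(\mu))+s_1^2$. The second factor equals $2t_1>0$ at $\mu=1$ and is non-decreasing. Hence $\beta(-t)$ is non-decreasing for $t\ge t_1$, and $\beta\ge s_1^2$ everywhere. In particular,
\[
a_\pm:=\alpha(x)+\beta(\pm y)\ge\alpha(x)+s_1^2\ge x^2.
\]

Let $(u_i)$ and $(v_j)$ be orthonormal eigenbases of $x$ and $y$, with eigenvalues $(x_i)$ and $(y_j)$. The matrix $c_{ij}=|\langle u_i,v_j\rangle|^2$ is doubly stochastic, and $\tr(F_1(x)F_2(y))=\sum c_{ij}F_1(x_i)F_2(y_j)$ for any functions $F_1,F_2$. Apply \eqref{eq:dual} to $G(x,\pm y-1)$ with $a=a_\pm$, and estimate $\tr a_\pm^{3/2}$ by Lemma \ref{lem:trace}. The result is
\[
\U(x,y)\ge\sum_{i,j}c_{ij}F(\alpha(x_i),y_j),
\]
where
\[
F(r,t)=\sum_{\pm}\Big[\tfrac13(\pm t-1)^3-(\pm t-1)\big(r+\beta(\pm t)\big)-\tfrac23\big(r+\beta(\pm t)\big)^{3/2}\Big].
\]
Since $\alpha$ and $F(r,\cdot)$ are even, it remains to prove that
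\begin{equation}\label{eq:scalar}
F(\alpha(s),t)+\chi(s)\ge\psi(t),\qquad s,t\ge0.
\end{equation}

On the curve, that is, for $s=\xi(\mu)$ and $t=\eta(\mu)$, we have
\begin{equation}\label{eq:avalues}
\alpha(s)+\beta(-t)=(1+t)^2,\qquad \alpha(s)+\beta(t)=\begin{cases}(1-t)^2,&\mu\le1,\\ s^2,&\mu\ge1.\end{cases}
\end{equation}
So the minus term of $F(\alpha(s),t)$ vanishes, and the plus term is the right hand side of \eqref{eq:oncurve}. Thus \eqref{eq:scalar} is an equality when $s=\theta(t)$.

Next, for $r\geq0$ the derivative
\[
\partial_rF(r,t)=2-\sqrt{r+\beta(t)}-\sqrt{r+\beta(-t)}
\]
is non-increasing in $t\ge0$. On $[0,t_1]$ this holds because $\sqrt{r+(1-t)^2}+\sqrt{r+(1+t)^2}$ is even and convex in $t$. On $[t_1,\infty)$ it holds because $\beta(t)$ is constant and $\beta(-t)$ is non-decreasing.

By \eqref{eq:avalues}, $\partial_rF(\alpha(s),\theta^{-1}(s))=1-\mu$ when $s=\xi(\mu)>s_1$. Comparison with \eqref{eq:chipsi} shows that $\chi'(s)=-\alpha'(s)\,\partial_rF(\alpha(s),\theta^{-1}(s))$ for $s>s_1$. For $s<s_1$ both sides vanish. Therefore, for $s\ne s_1$,
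\[
\frac{d}{ds}\big[F(\alpha(s),t)+\chi(s)\big]=\alpha'(s)\big[\partial_rF(\alpha(s),t)-\partial_rF(\alpha(s),\theta^{-1}(s))\big].
\]
This is non-positive for $s<\theta(t)$ and non-negative for $s>\theta(t)$. The left hand side of \eqref{eq:scalar} is thus smallest at $s=\theta(t)$, where it equals $\psi(t)$.
\end{proof}

\section{Martingale transforms}\label{s4}

Give $\Omega=\{-1,1\}^N$ the uniform probability measure. For $a\subset\{1,\dots,N\}$, let $\omega_a=\prod_{k\in a}\omega_k$. A function $X$ from $\Omega$ to the complex $n\times n$ matrices has a Walsh expansion $X=\sum_aX_a\omega_a$. With the convention $\max\emptyset=0$, its martingale differences are
\[
d_k=\sum_{\max a=k}X_a\omega_a,\qquad 0\le k\le N.
\]
So $d_0$ is constant, and for $k\geq1$, $d_k$ is $\omega_k$ times a function of $\omega_1,\dots,\omega_{k-1}$. Given complex numbers $\varepsilon_0,\dots,\varepsilon_N$ of modulus at most $1$, put
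\[
T_\varepsilon X=\sum_{k=0}^N\varepsilon_kd_k.
\]
For the inner product $\langle X,Z\rangle=\E\tr(XZ^*)$ we have $T_\varepsilon^*=T_{\bar\varepsilon}$. We write $\|X\|_{L^p}^p=\E\|X\|_p^p$ and, for a function $\phi$ on $\R_+$,
\[
\rho_\phi(X)=\E\tr\phi(|X|).
\]

\begin{lemma}\label{lem:modular}
If $\chi,\psi$ are associated with an admissible curve, then $\rho_\psi(T_\varepsilon X)\le\rho_\chi(X)$.
\end{lemma}

\begin{proof}
Let $x_k$ and $y_k$ be the Hermitian dilations of $\sum_{j\le k}d_j$ and $\sum_{j\le k}\varepsilon_jd_j$. The square of the dilation of $\varepsilon_kd_k$ is $|\varepsilon_k|^2$ times the square of the dilation of $d_k$. Averaging over $\omega_k$ and using Lemma \ref{lem:concave}, we get
\[
\E\,\U(x_k,y_k)\le\E\,\U(x_{k-1},y_{k-1}),\qquad 1\le k\le N.
\]
By the same lemma and \eqref{eq:origin},
\[
\U(x_0,y_0)=\tfrac12\big(\U(x_0,y_0)+\U(-x_0,-y_0)\big)\le0.
\]
Proposition \ref{prop:lower} now yields $\E\tr\psi(|y_N|)\le\E\tr\chi(|x_N|)$. Dilation repeats each singular value twice, so this is the claim.
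\end{proof}

We pass to $L^p$ norms by integrating over scales. For scalar martingales this is a known device; see \cite{Os}.

\begin{theorem}\label{thm:mart}
For $1<p<\infty$, and for all $n$, $N$, $\varepsilon$ and $X$ as above,
\[
\|T_\varepsilon X\|_{L^p}\le(p^*-1)\|X\|_{L^p}.
\]
\end{theorem}

\begin{proof}
Write $T=T_\varepsilon$. By duality we may assume that $p\ge2$. Since both sides are continuous in $p$, it is enough to treat $p>3$ and $2<p<3$.

Let $r>1$. For $\phi\in C^1(\R_+)$ with $\phi(0)=0$, put $c_r(\phi)=\int_0^\infty\phi'(u)u^{-r}\,du$. When this integral converges absolutely, Fubini's theorem gives
\begin{equation}\label{eq:scales}
r\int_0^\infty\rho_\phi(X/t)\,t^{r-1}\,dt=c_r(\phi)\|X\|_{L^r}^r.
\end{equation}

\emph{The case $p>3$.} The curve $\xi=\mu/p$, $\eta=(p-1)\mu/p$ is admissible. From \eqref{eq:chipsi} we obtain the absolutely convergent integrals
\begin{align*}
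c_p(\chi)&=2p^{p-2}\int_1^\infty(\mu-1)\mu^{1-p}\,d\mu=\frac{2p^{p-2}}{(p-2)(p-3)},\\
c_p(\psi)&=\Big(\frac p{p-1}\Big)^{p-1}\int_1^\infty\Big(\frac{p-2}p\mu-1\Big)(\mu-1)\mu^{-p}\,d\mu\\
&=\Big(\frac p{p-1}\Big)^{p-1}\Big(\frac1{p(p-3)}-\frac1{(p-1)(p-2)}\Big)=\frac{c_p(\chi)}{(p-1)^p}.
\end{align*}
Applying Lemma \ref{lem:modular} to $X/t$ and integrating as in \eqref{eq:scales} proves the theorem in this case.

\emph{The case $2<p<3$.} Here we add a quadratic term and dualize before integrating. Let $q=p/(p-1)$, so that $3/2<q<2$, and set
\[
w(\mu)=\max\{1,\mu\},\qquad W(\mu)=\int_0^\mu w(t)\,dt,\qquad \xi=\frac W{qw},\qquad\eta=\mu-\xi.
\]
Thus $\xi=\mu/q$ for $\mu\le1$ and $\xi=(\mu+\mu^{-1})/(2q)$ for $\mu\ge1$. We have $0<\xi'<1$ on $(0,1)$ and $0<\xi'<1/2$ on $(1,\infty)$, and $\xi\to\infty$. Hence the curve is admissible.

Put $\chi_1(s)=s^2+\chi(s)$ and $\psi_1(t)=t^2+\psi(t)$. The martingale differences are orthogonal, so $\|TX\|_{L^2}\le\|X\|_{L^2}$. Together with Lemma \ref{lem:modular}, this gives
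\begin{equation}\label{eq:mod1}
\rho_{\psi_1}(TX)\le\rho_{\chi_1}(X).
\end{equation}
By \eqref{eq:chipsi}, and since $2W=2\mu+(\mu-1)_+^2$,
\[
\chi_1'(\xi)=2\xi w=\frac{2W}q,\qquad\psi_1'(\eta)=2W-2\xi w=\frac{2W}p.
\]
Hence $\chi_1'$ and $\psi_1'$ are increasing homeomorphisms of $\R_+$. The Legendre transforms $\chi_1^*(u)=\sup_{s\ge0}(us-\chi_1(s))$ and $\psi_1^*$ therefore vanish at $0$ and satisfy
\begin{equation}\label{eq:legendre}
(\chi_1^*)'(2W/q)=\xi,\qquad(\psi_1^*)'(2W/p)=\eta.
\end{equation}

Given a matrix-valued $Z$ on $\Omega$, let $X(\omega)$ be obtained by applying $(\chi_1^*)'$ to the singular values of $T^*Z(\omega)$. Then
\[
\rho_{\chi_1^*}(T^*Z)=\re\langle X,T^*Z\rangle-\rho_{\chi_1}(X)\le\re\langle TX,Z\rangle-\rho_{\psi_1}(TX)\le\rho_{\psi_1^*}(Z).
\]
The first inequality is \eqref{eq:mod1}. The second follows from von Neumann's trace inequality $|\tr(YZ^*)|\le\sum_js_j(Y)s_j(Z)$ for the singular values $s_j$, and the definition of $\psi_1^*$.

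Because $3/2<q<2$, the integral $J=\int_0^\infty W^{1-q}\,d\mu$ is finite, and $\mu W^{1-q}$ tends to zero at both $0$ and $\infty$. By the definition of $\xi$ and an integration by parts, respectively,
\[
\int_0^\infty\xi\,W^{-q}w\,d\mu=\frac Jq,\qquad\int_0^\infty\mu\,W^{-q}w\,d\mu=\frac J{q-1}.
\]
It follows from \eqref{eq:legendre} that
\[
c_q(\chi_1^*)=\Big(\frac q2\Big)^{q-1}\frac Jq,\qquad c_q(\psi_1^*)=\Big(\frac p2\Big)^{q-1}\frac J{q(q-1)}.
\]
Since $p/q=1/(q-1)=p-1$, we have $c_q(\psi_1^*)=(p-1)^qc_q(\chi_1^*)$. Now \eqref{eq:scales} gives $\|T^*Z\|_{L^q}\le(p-1)\|Z\|_{L^q}$, and the theorem follows by duality.
\end{proof}

Recall that the UMD$_p$ constant of a Banach space is the supremum of the $L^p$ norms of transforms by signs of martingales with values in that space. We quote two classical results. First, the constant is unchanged if only the martingales on $\{-1,1\}^N$, $N\geq1$, are used \cite[Section 4.2]{HNVW}. Second, it equals $p^*-1$ for the space $\R$ \cite{Bu}. In particular,
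\begin{equation}\label{eq:burk}
\sup\frac{\|T_\varepsilon\phi\|_{L^p}}{\|\phi\|_{L^p}}=p^*-1,
\end{equation}
where the supremum is over all $N$, all $\varepsilon_k=\pm1$ and all non-zero $\phi:\Omega\to\R$ with $\E\phi=0$. The last condition is harmless, since $\phi$ can be multiplied by a new sign variable, placed first. As finite matrices are dense in $\Sp$, we obtain the following.

\begin{corollary}
The UMD$_p$ constant of $\Sp$ is $p^*-1$.
\end{corollary}

\section{Operator Lipschitz estimates}\label{s5}

We now represent divided differences as averages of martingale transforms. The representation is modelled on the L\'evy multipliers of Ba\~nuelos and Bogdan \cite{BB}. Martingales of block diagonal projections have been used to estimate other Schur multipliers in, for example, \cite{JOW,GPPW}.

\begin{proposition}\label{prop:comm}
Let $g:\R\to\C$ be Lipschitz, and let $H$ and $Z$ be $n\times n$ matrices, with $H$ Hermitian. Then
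\[
\|[g(H),Z]\|_p\le(p^*-1)\|g\|_{\Lip}\|[H,Z]\|_p.
\]
\end{proposition}

\begin{proof}
Assume that $\|g\|_{\Lip}=1$. Let $H=\sum_{i=1}^{N+1}\lambda_iP_i$ be the spectral decomposition, with $\lambda_1<\dots<\lambda_{N+1}$. The case $N=0$ is trivial. For $1\le l\le N$ put
\[
\sigma_l=\frac{g(\lambda_{l+1})-g(\lambda_l)}{\lambda_{l+1}-\lambda_l},\qquad S_l=\sum_{i\le l}P_i-\sum_{i>l}P_i.
\]
Then $|\sigma_l|\le1$, and the $S_l$ are commuting self-adjoint unitaries. Let $I_{ij}$ be the set of $l$ with $\min\{i,j\}\le l<\max\{i,j\}$. Conjugation by $S_l$ changes the sign of a block $P_iDP_j$ if $l\in I_{ij}$, and fixes it otherwise.

Let $\tau_1,\dots,\tau_N$ be independent exponential random variables, where $\tau_l$ has rate $\lambda_{l+1}-\lambda_l$. Almost surely they are distinct. For $i\ne j$, let $l(i,j)$ be the index in $I_{ij}$ for which $\tau_l$ is smallest, and define
\[
M_\tau(D)=\sum_{i\ne j}\sigma_{l(i,j)}P_iDP_j.
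\]
The probability that $l(i,j)$ is a given $l\in I_{ij}$ is $(\lambda_{l+1}-\lambda_l)/|\lambda_i-\lambda_j|$. Hence the expectation of $\sigma_{l(i,j)}$ is $(g(\lambda_i)-g(\lambda_j))/(\lambda_i-\lambda_j)$, and the expectation of $M_\tau([H,Z])$ is $[g(H),Z]$. It therefore suffices to show, for each fixed outcome, that
\begin{equation}\label{eq:Mtau}
\|M_\tau(D)\|_p\le(p^*-1)\|D\|_p
\end{equation}
for every matrix $D$.

Let $\pi$ be the permutation with $\tau_{\pi(1)}>\dots>\tau_{\pi(N)}$. For $\omega\in\Omega$, let $V(\omega)$ be the product of those $S_{\pi(k)}$ for which $\omega_k=-1$, and set
\[
X(\omega)=V(\omega)DV(\omega)=\sum_{i,j}\omega_{\pi^{-1}(I_{ij})}P_iDP_j.
\]
For $i\ne j$, the largest element of $\pi^{-1}(I_{ij})$ is $\pi^{-1}(l(i,j))$. With $\varepsilon_0=0$ and $\varepsilon_k=\sigma_{\pi(k)}$ we thus have
\[
T_\varepsilon X(\omega)=V(\omega)M_\tau(D)V(\omega).
\]
Since $V(\omega)$ is unitary, \eqref{eq:Mtau} follows from Theorem \ref{thm:mart}.
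\end{proof}

The next theorem gives the best constant in \eqref{eq:PS}. For the lower bound we separate the martingale differences by lacunary frequencies, an idea due to Bourgain \cite{Bo} and used for sharp constants in \cite{GMS}.

\begin{theorem}\label{thm:sa}
Let $g:\R\to\C$ be Lipschitz, and let $A,B$ be bounded self-adjoint operators on $\mathcal H$ with $A-B\in\Sp$. Then
\begin{equation}\label{eq:sa}
\|g(A)-g(B)\|_p\le(p^*-1)\|g\|_{\Lip}\|A-B\|_p.
\end{equation}
Moreover, there is a function $f:\R_+\to\R$ with $f(0)=0$ and $\|f\|_{\Lip}=1$ such that, for every $1<p<\infty$,
\begin{equation}\label{eq:sharp}
\sup_{A\ne B}\frac{\|f(A)-f(B)\|_p}{\|A-B\|_p}=p^*-1,
\end{equation}
the supremum being taken over real positive semidefinite matrices of all sizes.
\end{theorem}

\begin{proof}
For matrices, \eqref{eq:sa} is Proposition \ref{prop:comm} with
\[
H=\begin{pmatrix}A&0\\0&B\end{pmatrix},\qquad Z=\begin{pmatrix}0&I\\0&0\end{pmatrix}.
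\]
In general, let $Q_n$ be finite rank projections increasing to the identity, and put $A_n=Q_nAQ_n$ and $B_n=Q_nBQ_n$. The operator $g(A_n)-g(B_n)$ vanishes on the kernel of $Q_n$. The matrix case therefore bounds its norm by the right hand side of \eqref{eq:sa}. The sequences $A_n$ and $B_n$ are bounded and converge strongly, so $g(A_n)-g(B_n)\to g(A)-g(B)$ strongly. Closed balls of $\Sp$ are closed under weak operator convergence \cite[Chapter 2]{Simon}, and \eqref{eq:sa} follows.

We turn to the construction of $f$. Fix $N$, signs $\varepsilon_1,\dots,\varepsilon_N$ and an integer $R\ge3$. For $a\subset\{1,\dots,N\}$ put
\[
\lambda_a=\sum_{k\in a}R^k,\qquad\gamma_a=\sum_{k\in a}\varepsilon_kR^k.
\]
The numbers $\lambda_a$ are distinct. For $a\ne b$, with $a\triangle b$ denoting the symmetric difference,
\begin{equation}\label{eq:lac}
\lim_{R\to\infty}\frac{\gamma_a-\gamma_b}{\lambda_a-\lambda_b}=\varepsilon_{\max(a\triangle b)}.
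\end{equation}
Consider the piecewise linear function on $[0,\max_a\lambda_a]$ with nodes $(\lambda_a,\gamma_a)$. By \eqref{eq:lac}, its Lipschitz constant tends to $1$ as $R\to\infty$. Let $f_{\varepsilon,R}$ be this function divided by its Lipschitz constant. There are countably many choices of $(N,\varepsilon,R)$. Translating the graphs of all the $f_{\varepsilon,R}$ and joining them end to end, starting at the origin, we obtain the graph of a function $f:\R_+\to\R$ with $f(0)=0$ and $\|f\|_{\Lip}=1$.

Let $\phi=\sum_{a\ne\emptyset}\phi_a\omega_a$ be a non-zero real function on $\Omega$, and put $\phi_\emptyset=0$. The real symmetric matrix $C_\phi=(\phi_{a\triangle b})_{a,b}$ represents multiplication by $\phi$ in the Walsh basis. Its eigenvalues are the values of $\phi$, so
\[
\|C_\phi\|_p=2^{N/p}\|\phi\|_{L^p}.
\]
Let $c\ge0$ be the left endpoint of the interval on which $f$ is a translate of $f_{\varepsilon,R}$. Let $A$ be the diagonal matrix with entries $c+\lambda_a$. Let $Z$ be the real antisymmetric matrix with entries $\phi_{a\triangle b}/(\lambda_b-\lambda_a)$ for $a\ne b$, so that $[Z,A]=C_\phi$. The matrices $B_t=e^{tZ}Ae^{-tZ}$ are real and positive semidefinite, and $f(B_t)=e^{tZ}f(A)e^{-tZ}$. Hence
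\[
\lim_{t\to0}\frac{\|f(B_t)-f(A)\|_p}{\|B_t-A\|_p}=\frac{\|[Z,f(A)]\|_p}{\|C_\phi\|_p}.
\]
The matrix $[Z,f(A)]$ has zero diagonal, and its other entries are
\[
\frac{f_{\varepsilon,R}(\lambda_a)-f_{\varepsilon,R}(\lambda_b)}{\lambda_a-\lambda_b}\,\phi_{a\triangle b}.
\]
By \eqref{eq:lac}, it converges to $C_{T_\varepsilon\phi}$ as $R\to\infty$. The supremum in \eqref{eq:sharp} is therefore at least $\|T_\varepsilon\phi\|_{L^p}/\|\phi\|_{L^p}$. By \eqref{eq:burk} it is at least $p^*-1$, and by \eqref{eq:sa} it is no larger.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply \eqref{eq:sa} to the dilations $\widetilde A$, $\widetilde B$ and the odd extension $g$ of $f$. By Lemma \ref{lem:dil}, $\|g(\widetilde A)-g(\widetilde B)\|_p^p$ is the left hand side of \eqref{eq:main}, while $\|\widetilde A-\widetilde B\|_p^p=2\|A-B\|_p^p$. This proves \eqref{eq:main}. For real $f$ the two terms on the left coincide, which gives \eqref{eq:mainreal}. Finally, $f_s(A)=f(A)$ when $A\ge0$. The function in \eqref{eq:sharp} therefore satisfies $\|f_s\|_{\Lip,p}=p^*-1$ for every $p$, so neither constant can be lowered.
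\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} F. Andersson, M. Carlsson and K.-M. Perfekt, \emph{Operator-Lipschitz estimates for the singular value functional calculus}, Proc. Amer. Math. Soc. 144 (2016), 1867--1875; arXiv:1503.05023.

\bibitem{BB} R. Ba\~nuelos and K. Bogdan, \emph{L\'evy processes and Fourier multipliers}, J. Funct. Anal. 250 (2007), 197--213.

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{Bo} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. 21 (1983), 163--168.

\bibitem{Bu} D. L. Burkholder, \emph{Boundary value problems and sharp inequalities for martingale transforms}, Ann. Probab. 12 (1984), 647--702.

\bibitem{CMPS} M. Caspers, S. Montgomery-Smith, D. Potapov and F. Sukochev, \emph{The best constants for operator Lipschitz functions on Schatten classes}, J. Funct. Anal. 267 (2014), 3557--3579.

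\bibitem{CPSZ} M. Caspers, D. Potapov, F. Sukochev and D. Zanin, \emph{Weak type commutator and Lipschitz estimates: resolution of the Nazarov--Peller conjecture}, Amer. J. Math. 141 (2019), 593--610.

\bibitem{CGPT} J. M. Conde-Alonso, A. M. Gonz\'alez-P\'erez, J. Parcet and E. Tablate, \emph{Schur multipliers in Schatten--von Neumann classes}, Ann. of Math. 198 (2023), 1229--1260.

\bibitem{GMS} S. Geiss, S. Montgomery-Smith and E. Saksman, \emph{On singular integral and martingale transforms}, Trans. Amer. Math. Soc. 362 (2010), 553--575.

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia and S. Wang, \emph{Radial Schur multipliers on trees and the failure of Fourier--Schur transference}, arXiv:2610.15881.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

\bibitem{JOW} Y. Jiao, A. Os\c{e}kowski and L. Wu, \emph{Noncommutative good-$\lambda$ inequalities}, arXiv:1805.07057.

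\bibitem{Long} Z. Long, \emph{Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections}, arXiv:2610.10158.

\bibitem{Os} A. Os\c{e}kowski, \emph{Sharp Martingale and Semimartingale Inequalities}, Birkh\"auser, 2012.

\bibitem{Petz} D. Petz, \emph{Quasi-entropies for finite quantum systems}, Rep. Math. Phys. 23 (1986), 57--65.

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative martingale inequalities}, Comm. Math. Phys. 189 (1997), 667--698.

\bibitem{PS} D. Potapov and F. Sukochev, \emph{Operator-Lipschitz functions in Schatten--von Neumann classes}, Acta Math. 207 (2011), 375--389.

\bibitem{R} N. Randrianantoanina, \emph{Non-commutative martingale transforms}, J. Funct. Anal. 194 (2002), 181--212.

\bibitem{Simon} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

\end{thebibliography}

\end{document}
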